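# The BCH bound is exact up to a power of the length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a power of a prime $p$. We prove that the primitive narrow-sense BCH code of length $q^m-1$ has minimum distance exactly $\delta$ for every designed distance $\delta\le (q^m)^{c}$ prime to $p$, where $c>0$ depends only on $p$. For prime $q$, this determines the minimum distance of every such code with designed distance up to a fixed power of the length. The previous general range, for binary codes, was of order $m/\log m$. The proof bounds the low-degree cohomology of a wildly ramified cover whose points are minimum-weight codewords.

## 1. Introduction

Put $Q=q^m$. The primitive narrow-sense BCH code of designed distance $\delta$ is
$$C(q,m,\delta)=\Big\{(c_x)\in\mathbb F_q^{\mathbb F_Q^*}:\ \sum_x c_xx^j=0\ \text{ for }1\le j<\delta\Big\}.$$
Its Bose distance $d_B$ is the largest designed distance defining the same code, and its minimum distance satisfies $d\ge d_B\ge\delta$. Deciding when equality holds is a classical problem [MS, Research Problem 9.1], [Ch].

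**Previous results.** These are of three kinds.

* *All small $\delta$, for $q=2$.* Farr showed that $d=\delta=2\tau+1$ when $m>1+\log_2(\tau+1)!$ [MS, Ch. 9]. This covers $\delta$ up to about $2\log Q/\log\log Q$. Cohen's covering-radius theorem [Co] also requires $Q$ to be factorially large. I know of no larger range covering all $\delta$, and of no analogue for $q>2$.
* *Special families.* Equality is known when $\delta$ or $m$ has a special arithmetic shape. See [KL, Li] and the recent papers [A1, A2, Z1, Z2].
* *Counterexamples.* Charpin's conjecture $d\le d_B+4$ was disproved in [Z+], and Zheng [Z2] determined the exact distances of these counterexamples. They have $\delta$ comparable to $Q$.

**New results.** We pass from a logarithmic range to a polynomial one, in every characteristic.

**Theorem 1.** For each prime $p$ there is $Q_0(p)$ with the following property. Let $q$ be a power of $p$ and $Q=q^m\ge Q_0(p)$. If
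$$2\le\delta\le Q^{1/(65p^3)}\quad\text{and}\quad p\nmid\delta,$$
then $C(q,m,\delta)$ has minimum distance exactly $\delta$.

We have $C(q,m,\delta+1)\subseteq C(q,m,\delta)$, with equality when $q\mid\delta$. This gives the following.

**Corollary 2.** Let $Q\ge Q_0(p)$ and $\delta+1\le Q^{1/(65p^3)}$.

1. If $q$ is prime, then $d=d_B$. The common value is $\delta$ if $q\nmid\delta$, and $\delta+1$ otherwise.
2. For every $q$, we have $d\le\delta+1\le d_B+1$.

So Charpin's conjecture holds, in a stronger form, throughout this range. Theorem 1 also proves the conjecture of Ding, Du and Zhou [DDZ], that $d=d_B$ for $\delta=q^s+1$, whenever $Q\ge Q_0(p)$ and $1\le s\le m/(130p^3)$.

In the binary case we also count the minimum-weight words.

**Theorem 3.** Let $Q=2^m$, and let $\delta$ be odd with $9\le\delta\le Q^{1/520}$. The number of words of weight $\delta$ in $C(2,m,\delta)$ is
$$(1+\vartheta)\,Q^{(\delta+1)/2}/\delta!,\qquad |\vartheta|\le3Q^{-1/130}.$$

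The exponents are not optimized. For non-prime $q$ with $p\mid\delta$ and $q\nmid\delta$, we do not decide between $d=\delta$ and $d=\delta+1$.

**Method.** We obtain minimum-weight words from rational points on an $S_N$-cover $X$, where $N\approx\delta$. Standard bounds on its Betti numbers are factorial in $N$. We prove instead that $b_j(X)\le N^{O_p(j)}$.

Counting points by controlling low-degree cohomology follows Ellenberg–Venkatesh–Westerland [EVW]. Sawin [Sa] studied varieties of ordered roots through their $S_N$-action and their behaviour at infinity. Here the singular locus at infinity is too large for that approach to apply directly. We use a local product structure and a filtration, modelled on the Hochschild–Serre filtration, to prove a form of representation stability (compare [CEF]).

## 2. Reduction to a bound on Betti numbers

A *configuration* of size $w\geq 2$ over a field $F\supseteq\mathbb F_p$ consists of distinct points $a_1,\dots,a_w\in F$ and weights $e_i\in\mathbb F_p^*$ such that $\sum e_ia_i^j=0$ for $0\le j\le w-2$. By expansion at infinity, this is equivalent to
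$$\sum_i\frac{e_i}{x-a_i}=\frac{\kappa}{\prod_i(x-a_i)} \tag{1}$$
for a constant $\kappa$. Necessarily $\kappa=\sum e_ia_i^{w-1}\ne0$. This is a form of the good zero-set condition of [Z1].

Condition (1) is invariant under affine changes of $x$. Moving one point to $0$ turns a configuration of size $\delta+1$ over $\mathbb F_Q$ into a word of weight $\delta$ in $C(q,m,\delta)$.

### Configurations of bounded size

**Lemma 4.** If $w\ge2$ and $w\not\equiv1\pmod p$, then a configuration of size $w$ exists over every sufficiently large finite field of characteristic $p$.

*Proof.* We construct one over an iterated Laurent series field $F$ over $\mathbb F_p$, with $\kappa=e\gamma^{p-1}$ for some $e\in\mathbb F_p^*$ and $\gamma\in F^*$. This suffices. Indeed, $\mathbb F_p$ is algebraically closed in $F$, so $\operatorname{Spec}\mathbb F_p[a_i,(a_i-a_j)^{-1}]$ is geometrically integral, and the Lang–Weil theorem applies.

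For $w\le p$, take $a_i\in\mathbb F_p$ and $\kappa=1$, and define the weights by (1). We now pass from size $w$ over $F$ to size $w+p$ over $F((s))$.

Put $z=s^{1-p}$ and $u=1-x/z$. Take points $x_i$ of weight $e_i$, and points $z(1-\gamma s^{w-1}y_l)$ of weight $e$ for $l\in\mathbb F_p$. Here $x_i,y_l\in F[[s]]$ are unknowns with $x_i\equiv a_i$ and $y_l\equiv l \pmod s$. Let $L(g)$ be the weighted sum of a polynomial $g$ over these $w+p$ distinct points. We need $L$ to vanish on the following basis of the polynomials of degree at most $w+p-2$:
$$1,\qquad x^ju^p\ \ (0\le j\le w-2),\qquad x^{w-1}u^j\ \ (1\le j\le p-1).$$
Clearly $L(1)=0$. Impose the equations
$$L(x^ju^p)=0\quad(j\le w-2,\ p\nmid j),\qquad s^{(w-1)(p-1-j)}L(x^{w-1}u^j)=0\quad(1\le j\le p-1).$$
Their coefficients lie in $F[[s]]$. Modulo $s$ they become
$$\sum e_ix_i^j=0\ \ (j\le w-2,\ p\nmid j),\qquad \sum y_l^j=0\ \ (1\le j\le p-2),$$
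$$\sum e_ix_i^{w-1}+\kappa\sum y_l^{p-1}=0 .$$
The point $x_i=a_i$, $y_l=l$ is a solution. The Jacobian there has independent rows, by Vandermonde and because $p\nmid w-1$. So Hensel's lemma lifts the solution.

It remains to treat $\mu_i=L(x^{pi}u^p)=L(x^iu)^p$ for $0\le pi\le w-2$. These lie in $sF[[s]]$. Expand $x^iu$ in the basis above. The coefficients of the $x^ju^p$ are Taylor coefficients of $x^iu^{1-p}$ at $x=0$, so they lie in $F[[s]]$. Each $\mu_i$ is therefore the $p$-th power of an $F[[s]]$-linear combination of the $\mu_{i'}$. Comparing least valuations shows that all $\mu_i$ vanish.

The new constant is $(-z)^pL(x^{w-1}u^p)=(-z)^p\kappa(1+O(s))$, which again has the required form. ∎

### The main family

Fix a configuration of size $w_0\le4p$ over $\mathbb F_Q$. Lift its weights to $\{1,\dots,p-1\}$ and put
$$G=\prod(x-a_i)^{e_i},\qquad \Pi=\prod(x-a_i).$$
Then $G'/G=\kappa/\Pi$, $p\mid\deg G$, and $\deg G\le4p^2\le2p^3$. For a polynomial $B$ of degree $t\ge2$, put
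$$R=G(x)B(x^p)-1,\qquad N=\deg R=\deg G+pt .$$
At a root of $R$ we have $R'=\kappa/\Pi\neq0$, so $R$ is separable. Moreover
$$\frac{R'}R-\frac{G'}G=\frac{\kappa}{\Pi R}.$$
By (1), if $R$ splits over $\mathbb F_Q$ we obtain a configuration of size $w_0+N$.

Let $U\subset\mathbb A^{t+1}$ be the space of polynomials $B$ of degree exactly $t$. Let $X\to U$ be the étale $S_N$-cover parametrizing orderings $(x_1,\dots,x_N)$ of the roots of $R$. It is smooth and affine of dimension $t+1$. Put $k=\overline{\mathbb F}_p$ and fix a prime $\ell>N$.

**Theorem 5.**
(a) The geometric monodromy group of $X\to U$ contains $A_N$. It equals $S_N$ if $p=2$.
(b) If $N\ge8$, then $\dim H^j(X_k,\mathbb Q_\ell)\le N^{32p^3j}$ for all $j\ge1$.

Sections 3–6 prove Theorem 5. We first deduce the main results.

Put $\varepsilon=N^{32p^3}Q^{-1/2}$. Suppose that $N\ge8$, that $\varepsilon<1/2$, and that $X_k$ has $\sigma$ components, all defined over $\mathbb F_Q$. The trace formula, Poincaré duality and Deligne's weight bound [De] give
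$$\big|\,Q^{-t-1}\#X(\mathbb F_Q)-\sigma\,\big|\le\sum_{j\ge1}\varepsilon^j\le2\varepsilon<1. \tag{2}$$
If $8\le N\le Q^{1/(65p^3)}$, then $\varepsilon\le Q^{-1/130}<1/2$.

*Proof of Theorem 1.* Put $w=\delta+1$. Choose $Q_0(p)$ so that Lemma 4 handles all admissible sizes up to $10p^2$.

For larger $w$, choose $w_0\in[2,4p]$ with $w_0\equiv w\pmod{4p}$, and take a configuration of size $w_0$. Put $N=w-w_0$. Then $4\mid N$, and $N=\deg G+pt$ with $t\ge2$. By (2), it suffices to show that the components of $X_k$ are defined over $\mathbb F_Q$.

For $p=2$ there is only one component. For odd $p$, let $\beta$ be the leading coefficient of $B$. From $R'(x_i)=\kappa/\Pi(x_i)$, $R(a_i)=-1$ and $4\mid N$, we get
$$\prod_{i<j}(x_i-x_j)^2=(\kappa/\beta)^N(-\beta)^{w_0}.$$
If $w_0$ is odd, this is not a square in $k(U)$, so $X_k$ is connected. If $w_0$ is even, it is a square in $\mathbb F_Q(U)$, so $X_k$ has two components, both defined over $\mathbb F_Q$. ∎

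*Proof of Theorem 3.* Take $G=x^2+x$ and $N=\delta-1$, so that $t+1=(\delta-1)/2$. The roots of a split polynomial $P$ form a configuration exactly when $P'$ is a nonzero constant. Normalize $P$ so that $P'=1$.

If $P(0)=P(1)=0$, then $P-G$ is a square vanishing at $0$ and $1$. Hence $P=G\cdot(GB(x^2)+1)$ for a unique $B$. So $X(\mathbb F_Q)$ is the set of ordered configurations of size $\delta+1$ beginning with $0,1$. The number of words of weight $\delta$ is therefore $(Q-1)\#X(\mathbb F_Q)/\delta!$. Apply (2) with $\sigma=1$. ∎

## 3. Local structure at infinity

From now on we work over $k$, and points are $k$-points.

Let $\mathbf P=\mathbb P^{t+1}$ have coordinates $[B:c]$, where $\deg B\le t$. Viewing $GB(x^p)-c$ as a binary form of degree $N$ embeds $\mathbf P$ linearly in $\operatorname{Sym}^N\mathbb P^1$. Let $\overline X\subset(\mathbb P^1)^N$ be its preimage. Then $X$ is the open subset where $c\ne0$ and no $x_i$ equals $\infty$. Let $\Sigma\subset\mathbb P^1$ consist of $\infty$ and the roots of $G$.

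Fix $o=[B_0:0]$. Near $o$, normalize a linear form in $B$ to equal $1$, so that $c$ becomes a function. Let $(\mathcal O,\mathfrak m)$ be the henselian local ring of $\mathbf P$ at $o$.

Write $ps_\alpha$ for the multiplicity at $\alpha\in\mathbb P^1$ of $B_0(x^p)$, viewed as a form of degree $pt$. Thus $\sum s_\alpha=t$. The zero scheme of $GB(x^p)-c$ is finite and flat over $\mathcal O$. It has one local factor $\mathcal R_\alpha$ for each zero $\alpha$ of $GB_0(x^p)$. Put $u_\alpha=x-\alpha$ for finite $\alpha$, and $u_\infty=1/x$.

**Proposition 6.** There are integers $\nu_\alpha$ prime to $p$, with $\nu_\alpha=1$ for $\alpha\notin\Sigma$, and monic polynomials $P_\alpha\in\mathcal O[y]$ with $P_\alpha\equiv y^{s_\alpha}\pmod{\mathfrak m}$, such that:

1. $c$ and the lower coefficients of the $P_\alpha$ form a regular system of parameters of $\mathcal O$.
2. $\mathcal R_\alpha$ is the localization at $(\mathfrak m,\eta)$ of $\mathcal O[\eta]/(f_\alpha)$, where
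$$f_\alpha=\eta^{\max(0,-\nu_\alpha)}\big(P_\alpha(\eta^p)-c\,\eta^{\nu_\alpha}\big)$$
and $\eta$ is a unit multiple of $u_\alpha$.

*Proof.* We drop the subscript $\alpha$. Dehomogenize at $\alpha$ and divide by the dehomogenized $G$. The form becomes $\widetilde B(u^p)-c\,h(u)$, where $h\in k((u))$ and $h'\ne0$.

For a suitable uniformizer $\xi$ of $k[[u]]$, we have $h=g(\xi^p)+\xi^\nu$ with $g\in k[[y]]$ and $p\nmid\nu$. Indeed, at a root of $G$ the order of $h$ is prime to $p$, and we take $g=0$. Elsewhere $h$ is regular, and we split off the terms whose exponents are divisible by $p$. If $\alpha\notin\Sigma$, then $h'=-\kappa/(G\Pi)$ is a unit, so $\nu=1$.

The equation is now $H(\xi^p)=c\,\xi^\nu$, where $H\in\widehat{\mathcal O}[[y]]$ has reduction $\overline H$ of order $s$. We claim that
$$v^\nu H=P(yv^p) \tag{3}$$
for some unit $v\in\widehat{\mathcal O}[[y]]$ and some monic $P\equiv y^s$.

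Since $p\nmid ps-\nu$, there is $v_0\in k[[y]]^*$ with $v_0^{ps-\nu}=\overline H/y^s$. Given $v_i\equiv v_0\pmod{\mathfrak m}$, apply Weierstrass preparation in the coordinate $y_i=yv_i^p$. This gives $H=v_{i+1}^{-\nu}P_i(y_i)$, with unique monic $P_i\equiv y^s$ and unique $v_{i+1}\equiv v_0$.

If $v_i\equiv v_{i-1}\pmod{\mathfrak m^e}$, then $y_i\equiv y_{i-1}\pmod{\mathfrak m^{pe}}$. By uniqueness, $v_{i+1}\equiv v_i$ and $P_i\equiv P_{i-1}\pmod{\mathfrak m^{pe}}$. The iteration therefore converges, which proves (3).

With $\eta=\xi\,v(\xi^p)$, equation (3) gives
$$v(\xi^p)^\nu\big(H(\xi^p)-c\,\xi^\nu\big)=P(\eta^p)-c\,\eta^\nu.$$
This proves statement 2 over $\widehat{\mathcal O}$.

Next reduce (3) modulo $(\mathfrak m^2,c,y^s)$, noting that $v^p\equiv v_0^p\pmod{\mathfrak m^2}$. The lower coefficients of $P_\alpha$ span the same subspace of $\mathfrak m/(\mathfrak m^2,c)$ as the first $s_\alpha$ Taylor coefficients of $B$ at $\alpha^p$. Taken over all $\alpha$, these $t$ functionals are independent, because a form of degree $t$ vanishing on the divisor of $B_0$ is a multiple of $B_0$. This proves statement 1.

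Finally, the condition $f_\alpha(u_\alpha v)=0$ in $\mathcal R_\alpha$ is a finite polynomial system over $\mathcal O$ in the coefficients of $P_\alpha$ and the coordinates of $v\in\mathcal R_\alpha$. By Artin approximation [Ar, Theorem 1.10], it has a solution over $\mathcal O$ congruent to ours modulo $\mathfrak m^2$. The resulting homomorphism to $\mathcal R_\alpha$ is surjective by Nakayama's lemma. It is an isomorphism because both algebras are free of the same rank. ∎

Consequently, near a point $z$ above $o$, the scheme $\overline X$ is étale locally a **fibre product over the $c$-line** of schemes $Y_\alpha$. Here $Y_\alpha$ orders the roots of $f_\alpha$ near $0$, and depends only on $c$ and the coefficients of $P_\alpha$. This identification is made over an étale neighbourhood of $o$. It is equivariant for the stabilizer of $z$, and it preserves the conditions $x_i=x_j$ and $x_i\in\Sigma$.

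*Proof of Theorem 5(a).* Prescribing two distinct roots imposes two independent affine-linear conditions on $B$. So the variety of ordered pairs of distinct roots is irreducible, and the group is 2-transitive.

Apply Proposition 6 at a point where $B_0(x^p)$ has $t$ distinct zeros outside $\Sigma$. The local equations are $\eta^p-c\eta+\pi_i=0$, with $\pi_1,\dots,\pi_t$ independent coordinates, together with $\eta^{e_i}=c$. Adjoin $c^{1/(p-1)!}$. The latter equations then split, and the former define linearly disjoint cyclic extensions of degree $p$. Hence the group contains a $p$-cycle.

By Jordan's theorems [Wi, §13], a primitive group containing a transposition is $S_N$, and one containing a $p$-cycle with $p\le N-3$ contains $A_N$. Since $N\ge2p$, the result follows. ∎

We need a local version as well. Braces denote henselization of a polynomial ring at the origin.

**Lemma 7.** Let $P$ be the generic monic polynomial of degree $s\ge p^2$. Let $\Omega$ be the compositum of $\operatorname{Frac}k\{P,c\}$ with a separable closure of $\operatorname{Frac}k\{c\}$. The Galois group of $P(\eta^p)-c\eta$ over $\Omega$ contains $A_{ps}$.

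*Proof.* Over $k(P,c)$ the group contains $A_{ps}$, by the argument just given. Here the proof of Proposition 6 is applied, with $h=\eta$, at a point where $c=0$ and $P$ is squarefree.

The polynomial is homogeneous for positive weights on its variables. So the integral closure of $k[P,c]$ in its splitting field is a nonnegatively graded domain with degree-zero part $k$. It has a unique prime over the origin. The group over $\operatorname{Frac}k\{P,c\}$ is therefore the same.

Passing to $\Omega$ replaces this group by a normal subgroup with solvable quotient, since the Galois group of $\operatorname{Frac}k\{c\}$ is prosolvable. As $ps\ge8$, that subgroup still contains $A_{ps}$. ∎

## 4. A complex on the boundary

We use coefficients $\Lambda=\mathbb F_\ell$. Since $\ell>N$, representations of subgroups of $S_N$ are semisimple. We use the following standard properties of the middle perverse t-structure [BBD, §§2.2, 4.1, 4.2].

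**(P1)** The constant sheaf on a smooth variety of dimension $d$ lies in ${}^pD^{\ge d}$. This category is closed under extensions and summands. It is preserved by finite direct images, by $i^!$ and $Ri_*$ for locally closed immersions $i$, and by extension by zero along affine open immersions.

**(P2)** Restriction to a closed subset locally defined by $r$ equations maps ${}^pD^{\ge d}$ into ${}^pD^{\ge d-r}$. Hence pullback along a morphism $Y\to Y'$ of smooth varieties of equal dimension preserves ${}^pD^{\ge d}$: pull back to $Y\times Y'$ and restrict to the graph.

**(P3)** Let $Y$ be projective, let $M\in{}^pD^{\ge d}$, and let $Y'$ be the zero set of $r$ sections of an ample line bundle. Then $H^j(Y,M)\to H^j(Y',M)$ is injective for $j\le d-r$. For $r=1$ this is Artin vanishing on $Y\setminus Y'$. The general case follows using (P2).

Put
$$b=p^3,\qquad n=\lfloor t/p^2\rfloor .$$
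The conditions $c=0$ and $B\in k[y^{p^2}]$ define a linear subspace of $\mathbf P$ of dimension $n$. Let $Z\subset\overline X$ be its preimage. With $\iota:X\to\overline X$ the inclusion, put
$$K=(R\iota_*\Lambda)|_Z,$$
represented by a bounded-below complex of $S_N$-equivariant sheaves. By (P1)–(P3),
$$K\in{}^pD^{\ge n},\qquad H^j(X,\Lambda)\hookrightarrow H^j(Z,K)\quad(j\le n). \tag{4}$$

A *cluster* of $z=(x_i)\in Z$ is a nonempty set $\{i:x_i=\alpha\}$ with $\alpha\notin\Sigma$. Its size is a multiple of $b$. Indices with $x_i\in\Sigma$ belong to no cluster. For $D\subseteq\{1,\dots,N\}$, write $S_D$ and $A_D$ for the symmetric and alternating groups on $D$.

**Lemma 8.** Let $z\in Z$ have clusters $D_1,\dots,D_g$. Étale locally at $z$ we have $Z=Z_0\times Z_1\times\dots\times Z_g$, where $Z_i$ carries the indices in $D_i$ for $i\geq1$, and $Z_0$ carries the rest. There is a distinguished triangle $K\to\Psi'\to\Psi'\to$, where $\Psi'$ is a direct summand of
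$$\Psi=\Psi_0\boxtimes\Psi_1\boxtimes\dots\boxtimes\Psi_g .$$
All of this is equivariant for the stabilizer of $z$. Each $\Psi_i$ lies in degrees $\ge0$. For $i\ge1$, the group $A_{D_i}$ acts trivially on the stalk of $\mathcal H^0(\Psi_i)$ at $z$.

*Proof.* Inside $\{c=0\}$ and near $z$, the set $Z$ is defined by requiring every cluster size to be divisible by $b$. This is a separate condition on each factor $Y_\alpha$, which gives the product decomposition.

Let $\Psi$ be the restriction to $Z$ of the nearby cycles of $(R\iota_*\Lambda)|_{c\ne0}$ with respect to $c$. On $c\ne0$, the complement of $X$ involves only the factor $Y_\infty$, so this complex is an external product. Nearby cycles commute with external products over the base, by Gabber's Künneth theorem [Il, Théorème 4.7]. This gives the factorization of $\Psi$.

We have $K=R\Gamma(I,\Psi)$, where $I$ is the inertia group at $c=0$. The kernel $I'$ of $I\to\mathbb Z_\ell(1)$ has pro-order prime to $\ell$. So $\Psi'=\Psi^{I'}$ is a summand of $\Psi$, and a topological generator of $I/I'$ gives the triangle.

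For $i\ge1$, the stalk of $\mathcal H^0(\Psi_i)$ consists of functions on the components of the Milnor fibre. These components correspond to the cosets in $S_{D_i}$ of the group in Lemma 7. Hence $A_{D_i}$ acts trivially. ∎

The Künneth formula now gives:

**(★)** An irreducible constituent of $\mathcal H^j(K)_z$ under $\prod_iA_{D_i}$ is nontrivial on at most $j$ of the factors.

For a set $J$ of indices, let $U_J\subseteq Z$ be the open set where $J$ is a union of clusters. For $z\in U_J$, let $A_J(z)$ be the product of the groups $A_D$ over the clusters $D\subseteq J$ of $z$.

**Lemma 9.** An $S_J$-equivariant sheaf $\mathcal F$ on $U_J$ has a subsheaf $E_J\mathcal F$ with stalks $\mathcal F_z^{A_J(z)}$. The functor $E_J$ is exact and preserves ${}^pD^{\ge d}$.

*Proof.* Take a decomposition $J=J^+\sqcup J^-$. Let $V\subseteq U_J$ be the locus where $x_i\ne x_j$ for all $i\in J^+$ and $j\in J^-$. Its inclusion is an affine open immersion. Let $\rho$ be the quotient map of $(\mathbb P^1)^N$ by $S_{J^+}\times S_{J^-}$, and put $\chi=1\otimes\operatorname{sgn}$. The natural map
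$$\rho^*\big((\rho_*(\mathcal F|_V))^{\chi}\big)\longrightarrow\mathcal F|_V$$
identifies each stalk on the left with the part of $\mathcal F_z$ on which the stabilizer of $z$ acts through $\chi$.

Extend by zero and sum over all decompositions. On stalks we obtain, once each, the parts on which every $S_D$ with $D\subseteq J$ a cluster acts trivially or by its sign. Their direct sum is $\mathcal F_z^{A_J(z)}$. This constructs $E_J$, and exactness is clear.

The map $\rho$ is finite, and its source and target are smooth of dimension $N$. The last assertion therefore follows from (P1) and (P2). ∎

## 5. The filtration

A *type* is a pair $\tau=(T,J)$ arising as follows. For some $z\in Z$, the set $T$ consists of some of the clusters of $z$, and $J$ is the union of the others. Let $Z_\tau$ be the set of all $z$ giving rise to $\tau$, and put
$$U_\tau=U_J\cap\bigcap_{D\in T}U_D .$$
Then $Z_\tau$ is closed in $U_\tau$. It is defined there by requiring the coordinates within each $D\in T$ to coincide, and those outside $J\cup\bigcup T$ to lie in $\Sigma$.

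On $U_\tau$ define the exact functor
$$\Phi_\tau\mathcal F=E_J\mathcal F\Big/\sum_{D\in T}E_{J\cup D}\mathcal F .$$
Its stalk at $z$ is the summand of $\mathcal F_z$ that is fixed by $A_J(z)$ and has no $A_D(z)$-invariants for any $D\in T$.

With $i:Z_\tau\to U_\tau$ and $u:Z_\tau\to Z$ the inclusions, put
$$M_\tau=Ru_*\,i^!\,\Phi_\tau K .$$

**Proposition 10.** Every irreducible $S_N$-constituent of $H^j(Z,K)$ occurs in $\bigoplus_\tau H^j(Z,M_\tau)$.

*Proof.* Define $\operatorname{rk}(T,J)=(N+1)|T|+|J|$. For $z\in Z$, let $U_z$ be the intersection of the sets $U_D$ over the clusters $D$ of $z$. For an equivariant sheaf $\mathcal F$, define a subsheaf on $U_z$ by
$$\mathcal F^z_r=\sum_{\tau=(T,J):\ z\in Z_\tau,\ \operatorname{rk}\tau\le r}E_J\mathcal F .$$
At any $z'\in U_z$, the groups $A_D(z')$ commute as $D$ runs over the clusters of $z$. Decompose the stalk according to which of them act nontrivially. For fixed $z$, the rank increases strictly with $T$. It follows that
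$$\mathcal F^z_r/\mathcal F^z_{r-1}=\bigoplus_{\tau:\ z\in Z_\tau,\ \operatorname{rk}\tau=r}\Phi_\tau\mathcal F|_{U_z}. \tag{5}$$
Write $\mathrm{pr}_{z,\tau}:\mathcal F^z_r\to\Phi_\tau\mathcal F$ for the resulting projections.

*Comparison of nearby points.* Let $z'\in U_z$, so that $U_{z'}\subseteq U_z$, and let $\tau'=(T',J')$ be a type at $z'$. Let $T''$ consist of the clusters of $z$ that contain a member of $T'$. This gives a type $\tau''=(T'',J'')$ at $z$, with $|T''|\le|T'|$ and $J''\subseteq J'$. Hence
$$E_{J'}\mathcal F\subseteq E_{J''}\mathcal F,\qquad \operatorname{rk}\tau''\le\operatorname{rk}\tau'.$$
Suppose the ranks are equal. Then $J''=J'$, and the members of $T'$ lie one in each member of $T''$. The remainder of each member of $T''$ lies in $J'=J''$, so it is empty. Thus $\tau''=\tau'$.

We conclude that:

* $\mathcal F_r^{z'}\subseteq\mathcal F_r^z$ on $U_{z'}$;
* the restriction of $\mathrm{pr}_{z,\tau}$ to $\mathcal F_r^{z'}$ equals $\mathrm{pr}_{z',\tau}$ if $z'\in Z_\tau$, and is zero otherwise.

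*Filtering the Godement complex.* Let $C^\bullet\mathcal F$ be the Godement resolution on the étale site, formed using $k$-points. For Zariski open $V$ we have
$$\Gamma(V,C^a\mathcal F)=\prod_{z\in V}(L^a\mathcal F)_z,$$
where $L^0\mathcal F=\mathcal F$ and $L^{a+1}\mathcal F=C^0L^a\mathcal F/L^a\mathcal F$. The functors $L^a$ are exact and commute with restriction to open sets. Put
$$\Gamma_r^a=\prod_{z\in Z}(L^a\mathcal F_r^z)_z\ \subseteq\ \Gamma(Z,C^a\mathcal F).$$
This is a finite, exhaustive, $S_N$-stable filtration, with $\Gamma^a_{-1}=0$.

By the first conclusion above, $s\in\Gamma^a_r$ if and only if $s|_{U_z}\in\Gamma(U_z,C^a\mathcal F^z_r)$ for every $z$. So $\Gamma_r^\bullet$ is a subcomplex. By (5),
$$\Gamma_r^a/\Gamma_{r-1}^a=\bigoplus_{\operatorname{rk}\tau=r}\ \prod_{z\in Z_\tau}(L^a\Phi_\tau\mathcal F)_z=\bigoplus_{\operatorname{rk}\tau=r}\Gamma_{Z_\tau}(U_\tau,C^a\Phi_\tau\mathcal F).$$
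This identification commutes with the differentials. Indeed, by the second conclusion, the $\tau$-component of $s$ is given on $U_z$, for each $z\in Z_\tau$, by applying the sheaf map $\mathrm{pr}_{z,\tau}$ to $s|_{U_z}$.

The construction is functorial in $\mathcal F$, so we may apply it termwise to $K$. We obtain a finite equivariant filtration of $R\Gamma(Z,K)$ with graded pieces $\bigoplus_{\operatorname{rk}\tau=r}R\Gamma(Z,M_\tau)$. ∎

**Lemma 11.** Let $\tau=(T,J)$.

1. $M_\tau$ has no cohomology sheaves in degrees below $|T|$.
2. $M_\tau\in{}^pD^{\ge n-|T|}$.
3. If $D\subseteq J$ is a cluster of a point $z\in Z$, then $A_D$ acts trivially on $\mathcal H^*(M_\tau)_z$.

*Proof.* (1) This holds for $\Phi_\tau K$ by (★), and $i^!$ and $Ru_*$ preserve lower bounds on degrees.

(2) The complex $\Phi_\tau K$ has a Koszul resolution whose term in degree $-a$ is
$$\bigoplus_{T_1\subseteq T,\ |T_1|=a}E_{J\cup\bigcup T_1}K .$$
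Exactness is checked on stalks, by decomposing under the commuting groups $A_D(z)$ for $D\in T$. Each term lies in ${}^pD^{\ge n}$ by Lemma 9. So $\Phi_\tau K\in{}^pD^{\ge n-|T|}$, and (P1) applies.

(3) The construction $K\mapsto M_\tau$ is triangulated and is étale local over $\mathbf P$. Near $z$ it uses only the action of the stabilizer of $z$. By semisimplicity, triviality of the $A_D$-action on stalk cohomology passes to summands and cones. By Lemma 8, we may therefore replace $K$ by $\Psi=\Psi_D\boxtimes\Psi''$, where $\Psi_D$ is the factor belonging to $D$.

Since $D\subseteq J$, the sets $U_\tau$ and $Z_\tau$ impose no condition on that factor near $z$. Thus $\Phi_\tau\Psi=(E_D\Psi_D)\boxtimes\Phi''$ for a complex $\Phi''$ on the other factor. The functors $i^!$ and $Ru_*$ act only on that other factor, and they commute with external products [SGA4½, Th. finitude, 1.9 and Appendice]. We obtain a complex $(E_D\Psi_D)\boxtimes M''$. By the definition of $E_D$, the group $A_D$ acts trivially on its stalk at $z$. ∎

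**Theorem 12.** If $3j<n$, then every irreducible $S_N$-constituent of $H^j(X,\Lambda)$ has a nonzero vector fixed by $A_{b(n-3j)}$.

*Proof.* Put $r=n-3j$. By (4) and Proposition 10, it suffices to prove the following for each type $\tau=(T,J)$. Let $\lambda$ be an irreducible representation of $S_J$ with no $A_D$-fixed vector for any $D\subseteq J$ of size $br$. (This hypothesis is vacuous if $|J|<br$.) Then $\lambda$ does not occur in $H^j(Z,M_\tau)$.

By Lemma 11(1), we may assume $|T|\le j$. The support of $M_\tau$ lies in a product $Y\times W$, defined as follows.

* $Y$ parametrizes the coordinates outside $J$, where those within each $D\in T$ coincide and the rest lie in $\Sigma$. It is smooth and projective of dimension $|T|$.
* $W\subseteq(\mathbb P^1)^J$ consists of the tuples in which every multiplicity is divisible by $b$. It is finite over the projective space of binary forms $F(x^b)$ of degree $|J|$.

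Fix $y\in Y$, and let $M_y$ be the restriction of $M_\tau$ to $\{y\}\times W$. By Lemma 11(2) and (P2), $M_y\in{}^pD^{\ge n-2j}$.

Choose $\alpha\in\mathbb P^1\setminus\Sigma$ different from all coordinates of $y$. Let $W'\subseteq W$ be the locus where at least $br$ coordinates equal $\alpha$. It is defined by the $r$ linear conditions that $F$ vanish to order $r$ at $\alpha^b$, and it may be empty. By (P3),
$$H^{j'}(W,M_y)\hookrightarrow H^{j'}(W',M_y)\qquad\text{for } j'\le n-2j-r=j .$$

At each point of $W'$ in the support of $M_y$, the coordinates equal to $\alpha$ form a cluster $D\subseteq J$ of size at least $br$. By Lemma 11(3), $A_D$ acts trivially on the stalk there.

Push $M_y|_{W'}$ forward to $W'/S_J$. The stalks of the direct image are induced from these stalks. By Frobenius reciprocity, its $\lambda$-isotypic part is zero. Therefore $\lambda$ does not occur in $H^{j'}(W,M_y)$ for any $y$ and any $j'\le j$.

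Proper base change and the Leray spectral sequence for $Y\times W\to Y$ finish the proof. ∎

## 6. Proof of Theorem 5(b)

We use two further published results.

* **Deligne's weak Lefschetz theorem** [K1, Corollary A.5], applied repeatedly. If $V\to\mathbb A^d$ is étale and $L$ is a general affine $j$-plane, then $H^j(V,\mathbb Q_\ell)\to H^j(V|_L,\mathbb Q_\ell)$ is injective.
* **Katz's bound** [K2]. A closed subscheme of $\mathbb A^v$ defined by $e$ equations of degree at most $f$ has total compactly supported Betti number at most $6\cdot2^e(ef+3)^{v+1}$.

Since $X$ is affine, we may assume $1\le j\le t+1$. Put $r=\min(N,6p^3j)$. We have $N-bn\le3p^3$, and hence $N-b(n-3j)\le6p^3j$.

It follows that $H^j(X,\Lambda)$ is spanned by its $A_J$-invariants, as $J$ ranges over the sets of size $N-r$. For $3j<n$ this is Theorem 12. For $3j\ge n$ it is trivial, since then $r=N$.

The same holds with $\mathbb Q_\ell$-coefficients. Indeed, $H^j(X,\mathbb Z_\ell)/\ell$ embeds in $H^j(X,\Lambda)$, invariants lift because $\ell>N$, and Nakayama's lemma applies. Thus
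$$\dim H^j(X,\mathbb Q_\ell)\le N^r\dim H^j(X/A_J,\mathbb Q_\ell). \tag{6}$$

We now describe $X/A_J$ using few extra variables. Let $\theta_+$ and $\theta_-$ be the sums of the even and the odd permutations of the monomial $x_1^{N-1}x_2^{N-2}\cdots x_{N-1}$. Their difference is the Vandermonde determinant, which is a unit on $X$. So, in every characteristic, $X/A_N\to U$ is defined by $(\theta-\theta_+)(\theta-\theta_-)=0$.

Let $\beta$ be the leading coefficient of $B$. Define a variety $V$, in the variables $B,u,x_1,\dots,x_r,\theta$, by
$$u\beta=1,\qquad R(x_1)=\dots=R(x_r)=0,\qquad \theta^2-(\theta_++\theta_-)\theta+\theta_+\theta_-=0 .$$
The coefficients of the last equation have degree at most $2N-2$ in the elementary symmetric functions of the roots, and each of those has degree at most $2$ in $(B,u)$. So these are $r+2$ equations of degree at most $4N$.

The variety $V$ is finite étale over $U$, and corresponds to the $S_N$-set $\{1,\dots,N\}^r\times S_N/A_N$. This set has a point with stabilizer $A_J$. Hence $X/A_J$ is open and closed in $V$.

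Restrict $B$ to a general affine $j$-plane. The result is a smooth closed subscheme of $\mathbb A^{j+r+2}$. Weak Lefschetz, Poincaré duality, Katz's bound and (6) give
$$\dim H^j(X,\mathbb Q_\ell)\le N^r\cdot6\cdot2^{r+2}\big(4N(r+2)+3\big)^{j+r+3}\le N^{5r+3j+11}\le N^{32p^3j}.$$
Here we used $N\ge8$, $r\le N$ and $r\le6p^3j$. This proves Theorem 5, and with it Theorems 1 and 3. ∎
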